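\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\sat}{\mathrm{sat}}
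\newcommand{\red}{\mathrm{red}}
\newcommand{\tame}{\mathrm{tame}}
\newcommand{\dlog}{\mathrm{dlog}\,}
\newcommand{\sss}{\par\medskip\noindent\refstepcounter{equation}{\bfseries(\theequation)}\ }

\begin{document}
\title[A logarithmic formula for Edixhoven's jumps]{A logarithmic formula for Edixhoven's jumps of abelian varieties and Picard varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eriksson, Halle and Nicaise computed Edixhoven's jumps of a Jacobian from the logarithmic canonical forms on a model of the curve. We extend their description to all abelian varieties, with no condition on the ramification. The jumps are the normalized pole orders of the invariant differential forms along a single divisor. Such a divisor always exists, and one occurs on every log regular model. We also express the jumps of the Picard variety of a smooth and proper variety of index one and arbitrary dimension in terms of the Witt vector cohomology of an $sncd$-model. For curves, this reduces to the formula of Eriksson, Halle and Nicaise.
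\end{abstract}

\maketitle

\section{Introduction}
Fix a complete discrete valuation ring $R$ with fraction field $K$ and algebraically closed residue field $k$, of characteristic exponent $p$. The N\'eron model of an abelian $K$-variety $A$ usually changes when $K$ is replaced by a finite extension. Edixhoven \cite{Ed} showed that for extensions of degree prime to $p$, this change is governed by $g=\dim A$ real numbers $j_1\leq\dots\leq j_g$, the \emph{jumps} of $A$. If $A$ becomes semi-stable over a tame extension, they can be read from the Galois action on the semi-stable model. Otherwise they are given by a limit over all tame extensions, and the problem is to compute them from one model over $R$.

This problem has been solved for the Jacobian of a curve $C$ of index one. Halle \cite{Ha} proved that the jumps depend only on the combinatorial reduction data of $C$; see also \cite{HN}. Eriksson, Halle and Nicaise \cite[\S4.3 and Theorem 4.4.1]{EHN} identified them with the elementary divisors of two lattices of logarithmic canonical forms on a log regular model of $C$, and derived a closed formula for their multiplicities \cite[Theorem 5.4.1]{EHN}. They expected that their approach could be extended to all abelian varieties. Kaya, Maex and Waeterschoot \cite{KMW} recast the result in terms of a valuation on the space of canonical forms, built from the weight functions of \cite{MN}, and asked for an analogous valuation on the invariant forms of any abelian variety. In other directions, Overkamp \cite{Ov} treated certain semi-abelian Jacobians, and Overkamp and Vanni \cite{OV} proved that the jumps are rational for unirational groups and for abelian varieties with potentially totally multiplicative reduction. In the wildly ramified case, we know of no published description of the jumps on models of relative dimension greater than one.

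We give two such descriptions. The first applies to an arbitrary abelian variety $A$ and uses a model $\cX$ of $A$ itself, with special fiber $\sum N_iE_i$. The role of the logarithmic canonical sheaf is taken over by the sheaf $\cE$ of logarithmic one-forms twisted by the different. We show that the lattices of \cite{EHN} are obtained from the global sections of twists of $\cE$ (Theorem \ref{thm-log}). If $\nu_1(E_i)\leq\dots\leq\nu_g(E_i)$ are the pole orders along $E_i$ of the N\'eron differentials with respect to $\cE$, in the sense of elementary divisors, then
$$j_a=\max_i\frac{\nu_a(E_i)}{N_i}\qquad(1\leq a\leq g),$$
and one component realizes all the maxima (Theorem \ref{thm-formula}). These statements hold on every log regular model. They also hold on every sufficiently large normal model, so that they do not depend on resolution of singularities.

On an $sncd$-model, much of this information is combinatorial. Let $\mu_i$ be the logarithmic pole order along $E_i$ of a N\'eron volume form. We prove that for every integer $d\geq1$, whether or not it is prime to $p$,
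$$\sum_{a=1}^g\lfloor dj_a\rfloor=\max\Big\{\sum_{i\in J}k_i\mu_i\ \Big|\ \bigcap_{i\in J}E_i\neq\emptyset,\ \gcd_{i\in J}N_i=1,\ k_i\in\N,\ \sum_{i\in J}k_iN_i=d\Big\}$$
(Theorem \ref{thm-num}). The right hand side does not involve the characteristic of $k$. The same data single out a component that computes all the jumps, and they determine the denominators of the jumps and the difference between the multiplicities of $j$ and $1-j$. We do not prove that they determine the jumps completely; this is why the first formula uses the finer numbers $\nu_a(E_i)$.

The second description views a Jacobian as a Picard variety. For a smooth and proper variety $X$ of index one with an $sncd$-model $\cX$, we compute the jumps of the Picard variety of $X$ from the Witt vector cohomology of the fractional multiples of $\cX_k$ (Theorem \ref{thm-pic}). When the Picard scheme is smooth and certain cohomology modules have no torsion, the multiplicity of each jump is the dimension of the first cohomology of an explicit line bundle on a part of the special fiber (Corollary \ref{cor-pic}). For curves both conditions are automatic, and we recover \cite[Theorem 5.4.1]{EHN}. An example shows that Witt vectors cannot be avoided in general.

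The proofs rest on two facts. The jumps measure the largest analytic discs through the origin of $A$ (Theorem \ref{thm-disc}, which shows in passing that they are rational and smaller than one). These discs produce divisors along which invariant forms have large poles. In the opposite direction, summing the points of a moving multisection bounds the poles along every divisor, however wild (Proposition \ref{prop-trace}).

\subsection*{Notation}
We fix a uniformizer $\pi$ of $R$ and a separable closure $K^s$ of $K$, with valuation ring $R^s$ and valuation $v$ normalized by $v(\pi)=1$. For $d$ prime to $p$ we put $K(d)=K(\pi^{1/d})$, with valuation ring $R(d)$. We write $\Z_{(p)}$ for the ring of rational numbers with denominator prime to $p$, and $0\in\N$.

A \emph{model} of a smooth and proper $K$-variety is a normal, flat and proper $R$-scheme $\cX$ with that generic fiber. It carries the log structure defined by $\cX_k$, and $\Omega^{\log}_{\cX/R}$ is its sheaf of logarithmic one-forms over $\Spec R$ with the standard log structure. Log regularity \cite{Ka} is understood in the \'etale topology. An $sncd$-model is a regular model whose special fiber has strict normal crossings. The base ring in \cite{EHN} is only assumed to be henselian, but neither jumps nor $sncd$-models are affected by completion.

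\section{Preliminaries on jumps and bounded power series}
\subsection{Jumps and lattices}
\sss Let $A$ be an abelian $K$-variety of dimension $g>0$ with N\'eron model $\cA$, and let $\cA(d)$ be the N\'eron model of $A(d)=A\times_KK(d)$. Let $c_1(d)\leq\dots\leq c_g(d)$ be the lengths of the cyclic factors of $\Lie\,\cA(d)/(\Lie\,\cA\otimes R(d))$. The jumps of $A$ are the limits $j_a=\lim c_a(d)/d$, where the integers $d$ prime to $p$ are ordered by divisibility \cite[6.1.3.7]{HN}. Their sum is denoted by $c_{\tame}(A)$. We put
$$V=H^0(A,\Omega^1_{A/K}),\qquad \Omega_{\can}(A)=(\Lie\,\cA)^\vee\subset V,$$
$$\Omega_{\sat}(A)=\bigcap_d\Omega_{\can}(A(d))\otimes_{R(d)}R^s\subset V\otimes_KK^s.$$
For a Jacobian, these are the canonical and the saturated lattice of \cite{EHN}.

\sss\label{sss-neron} If $R\to\Lambda$ is a regular homomorphism of Noetherian rings, then $\Lambda$ is a filtered colimit of smooth $R$-algebras by Popescu's theorem \cite[Tag 07GC]{St}, so that $\cA(\Lambda)=A(\Lambda[1/\pi])$. This applies to the completed local rings of smooth $R$-schemes, such as $R[[T]]$.

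\subsection{Bounded formal maps}
\sss\label{sss-gauss} For $w\in\Q^s$ and a power series $f=\sum c_IT^I$ in $s$ variables over a finite extension of $K$, put
$$v_w(f)=\inf_I\,(v(c_I)+w\cdot I).$$
When this infimum is finite it is attained, since the terms lie in a discrete group. In that case $v_{w'}(f)$ tends to $v_w(f)$ as $w'$ decreases to $w$. Let $\Lambda_w$ be the ring of series over $K$ with $v_w\geq0$. A non-zero element of $\Lambda_w[1/\pi]$ has an initial form in $k[\pi^{\pm1}][[T]]$, where $k[\pi^{\pm1}]$ is the graded ring of $K$. Initial forms are multiplicative, so $v_w$ is a valuation on $\Lambda_w$.

\sss\label{sss-bounded} Fix a finite Galois extension $L/K$ over which $A$ is semi-stable. Let $\cA_L$ be the N\'eron model over its valuation ring $R_L$, and choose coordinates $y_1,\dots,y_g$ on the formal group of $\cA_L$. This formal group commutes with further base change \cite[IX.3.3]{SGA7}.

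A \emph{formal map} to $A$ over a finite separable extension $K'/K$ is a point of $A(K'[[T_1,\dots,T_s]])$ that specializes to the origin at $T=0$. If $s=1$, we call it a \emph{curve}. A formal map $\gamma$ is \emph{$w$-bounded} if $v_w(y_i(\gamma))\geq0$ for all $i$. This does not depend on the coordinates. The $w$-bounded maps form a group that is stable under Galois conjugation and uniquely divisible by the integers prime to $p$. A $w$-bounded map over $K$ defines a point of $A(\Lambda_w[1/\pi]\otimes_KL)$. This point is Galois invariant, as one can check in $L[[T]]$, so it belongs to $A(\Lambda_w[1/\pi])$.

\section{The jumps as radii of discs}
\subsection{Polydiscs in formal groups}
\sss Let $B$ be an abelian $K$-variety. Suppose that for all $s$ and $w\in\Q^s$ we are given a group $\cG(w)$ of formal maps to $B$ over $K$. We call $\cG$ a \emph{polydisc}, with weights $u_i\in\Q$, if there are formal coordinates $x_i$ on $B$ at the origin, defined over $K$, such that
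$$\cG(w)=\{\gamma\mid v_w(x_i(\gamma))\geq u_i\text{ for all }i\}$$
for all $w$. A \emph{basis} is a family of curves $\gamma_i\in\cG(u_i)$ such that the inverse of $(T_i)\mapsto\sum\gamma_i(T_i)$ is such a coordinate system. Then $\cG(w)$ consists of the sums $\sum\gamma_i(\phi_i)$ with $\phi_i(0)=0$ and $v_w(\phi_i)\geq u_i$.

By the formal inverse function theorem, applied after rescaling the variables, being a basis is a condition on the tangent vectors of the $\gamma_i\in\cG(u_i)$ only. In particular, the coordinate axes form a basis. Moreover, a basis remains one if we add $\gamma_l(cT^q)$ to $\gamma_i$, where $l\neq i$ and $v(c)+qu_i\geq u_l$.

The elimination in the next proof is modelled on the reduction of $p$-polynomials by Tits \cite[Appendix B]{CGP} and by van den Dries and Kuhlmann \cite{DK}.

\begin{lemma}\label{lem-key}
Assume that $p>1$. Let $\cG$ be a polydisc, let $\chi$ be a formal function on $B$ over $K$ vanishing at the origin, and let $\lambda_0<\lambda_1$ be rational numbers such that
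$$v_w(\chi(\gamma))\geq\lambda_0,\qquad v_w(\chi(\gamma+\gamma')-\chi(\gamma)-\chi(\gamma'))\geq\lambda_1$$
for all $w$ and all $\gamma,\gamma'\in\cG(w)$. For $\lambda\leq\lambda_1$, let $\cG_\lambda(w)$ be the subgroup of $\cG(w)$ defined by $v_w(\chi(\gamma))\geq\lambda$. Then $\cG_{\lambda_1}$ is a polydisc.
\end{lemma}
\begin{proof}
We raise $\lambda$ from $\lambda_0$ to $\lambda_1$ in finitely many steps. Suppose that $\lambda<\lambda_1$ is rational and that $\cG_\lambda$ is a polydisc, with basis $(\gamma_i)$ and weights $(u_i)$. The \emph{level} of a monomial $cT^q$ of $\chi_i=\chi(\gamma_i)$ is $v(c)+qu_i$; it is at least $\lambda$. Throughout the proof we discard terms of level at least $\lambda_1$. With this convention, $\chi(\sum\gamma_i(\phi_i))=\sum\chi_i(\phi_i)$.

\emph{Step 1: reducing the basis.} For a prime $\ell\neq p$, replacing $\gamma_i$ by $\gamma_i-\ell^{-1}\sum_{\zeta^\ell=1}\gamma_i(\zeta T)$ deletes from $\chi_i$ the monomials of degree divisible by $\ell$, and does not change $\gamma_i$ modulo $T^\ell$. Doing this for all $\ell$, we may assume that all degrees occurring in the $\chi_i$ are powers of $p$. The operations below preserve this property, so this is done only once.

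Call $i$ \emph{active} if $\chi_i$ has a monomial of level $\lambda$. The one of lowest degree, $c_iT^{q_i}$, is its \emph{leading term}, and $v(c_i)+q_i\Z$ is its \emph{class}. We put $q_i=\infty$ for inactive $i$. The basis is \emph{reduced} if the classes of the active indices are pairwise disjoint.

Suppose that the classes of $i\neq l$ meet and $q_l\leq q_i$. Since $k$ is algebraically closed, there is a $c\in K$ with $v(c_i+c_lc^{q_l})>v(c_i)$. Then $v(c)+(q_i/q_l)u_i=u_l$, so we may add $\gamma_l(cT^{q_i/q_l})$ to $\gamma_i$. This \emph{move} increases $q_i$. Now treat the degrees $q=1,p,p^2,\dots$ in turn, and examine the indices with $q_i=q$ one at a time. Keep $i$ if its class is disjoint from those of the indices kept so far, and otherwise apply a move with a kept index $l$. The corrections have order $q/q_l\to\infty$, so the process converges $T$-adically to a reduced basis.

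\emph{Step 2: raising the level.} Let the basis be reduced. For $\mu\geq\lambda$, put $u_i(\mu)=(\mu-v(c_i))/q_i$ if $i$ is active, and $u_i(\mu)=u_i$ otherwise. Let $\lambda'$ be the largest $\mu\leq\lambda_1$ such that $v_{u_i(\mu)}(\chi_i)\geq\mu$ for all $i$. An inactive index imposes the bound $\mu\leq v_{u_i}(\chi_i)$. For active $i$, a monomial $cT^q$ with $q<q_i$ imposes the bound
$$\mu\leq(q_iv(c)-qv(c_i))/(q_i-q),$$
while one with $q>q_i$ satisfies $v(c)+qu_i(\mu)>\mu$ for all $\mu>\lambda$. Hence $\lambda'>\lambda$, and $\lambda'\in\{\lambda_1\}\cup D^{-1}\Z$ for an integer $D$ that depends only on the finite $q_i$ and the weights of the inactive indices.

We claim that $\cG_{\lambda'}$ is the polydisc with basis $(\gamma_i)$ and weights $u_i(\lambda')$. It clearly contains that polydisc. Conversely, let $\gamma=\sum\gamma_i(\phi_i)\in\cG_{\lambda'}(w)$, and suppose that the minimum $\mu$ of the numbers $v_w(c_i\phi_i^{q_i})$, for $i$ active, is smaller than $\lambda'$. After increasing $w$ slightly, we have $\lambda<\mu<\lambda'$. Then every monomial other than the leading terms contributes a series with $v_w>\mu$ to $\sum\chi_i(\phi_i)$. The initial form of $c_i\phi_i^{q_i}$ only involves powers of $\pi$ with exponent in the class of $i$, because $k$ has characteristic $p$. So these initial forms cannot cancel, and $v_w(\chi(\gamma))=\mu$. This contradiction proves the claim.

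\emph{Step 3: termination.} Suppose that $\lambda'<\lambda_1$. For the new weights, the monomials of level $\lambda'$ are the old leading terms and some \emph{new} terms. If $i$ was active, the new terms of $\chi_i$ have degree less than $q_i$. Run Step 1, examining in each degree the old leading terms first. As long as no new term has been kept, each kept $\chi_l$ has a single monomial of level $\lambda'$. A move then deletes one new term and has no other effect in that level, and each old leading term is kept when its degree is reached.

There are thus two cases. If no new term is ever kept, the $q_i$ and the weights of the inactive indices are unchanged. This cannot happen infinitely many times in a row, since the levels then increase in $D^{-1}\Z$. Otherwise, let $q$ be the degree of the first new term that is kept. The list of the $q_i$, sorted in increasing order, retains its entries up to $q$ and acquires a further entry $q$. So it decreases in the lexicographic order, which can happen only finitely often.
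\end{proof}

\subsection{A valuation on the Lie algebra}
The next theorem describes a non-archimedean analogue of the Kobayashi--Royden metric on $\Lie\,A$.

\begin{theorem}\label{thm-disc}
The jumps of $A$ lie in $\Q\cap[0,1)$, and there is a basis $\xi_1,\dots,\xi_g$ of $\Lie\,A$ with the following properties. Put $v_A(\sum c_a\xi_a)=\min_a(v(c_a)+j_a)$.
\begin{enumerate}
\item For $r\in\Q$, a vector $\xi\in\Lie\,A$ is the tangent vector of a $(-r)$-bounded curve over $K$ if and only if $v_A(\xi)\geq r$.
\item For $d$ prime to $p$, the vectors $\pi^{-\lfloor dj_a\rfloor/d}\xi_a$ form a basis of $\Lie\,\cA(d)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We construct rational numbers $j_a\in[0,1)$ satisfying (1) and (2). By (2), they are then the jumps.

Let $n=[L:K]$, let $\pi_L$ be a uniformizer of $L$, and let $G_1$ be the wild inertia subgroup of $G=\Gal(L/K)$. Let $B$ be the Weil restriction of $A_L$ to $K$. Formal maps to $B$ over $K$ are the same as formal maps to $A$ over $L$. Writing $y_i=\sum_{b=0}^{n-1}y_{ib}\pi_L^b$, we obtain coordinates $y_{ib}$ on $B$, and
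\begin{equation}\label{eq-coord}
v_w(y_i(\gamma))=\min_b\,(v_w(y_{ib}(\gamma))+b/n).
\end{equation}
For $\lambda>0$, let $\cH_\lambda(w)$ be the group of $w$-bounded maps $\gamma$ over $L$ such that $v_w(y_i(\sigma\gamma-\gamma))\geq\lambda$ for all $i$ and all $\sigma\in G_1$. We claim that $\cH_\lambda$ is a polydisc in $B$ for arbitrarily large $\lambda$. If $p=1$, then $G_1$ is trivial and this follows from \eqref{eq-coord}.

Let $p>1$. For $\sigma\in G_1$ and $c\in L$ we have $v(\sigma c-c)\geq v(c)+1/n$. Therefore, modulo series with $v_w\geq1/n$, the group $G_1$ acts on bounded maps through its action on the special fiber of $\cA_L$. The fixed locus of the latter action is a group scheme over the perfect field $k$. Its completed local ring is thus the quotient of a power series ring by $p$-power powers of some of the variables \cite[VII$_{\mathrm B}$, \S5]{SGA3}. So we may choose the coordinates $y_i$ such that its ideal is $(y_1^{q_1},\dots,y_t^{q_t})$. Then $\cH_{1/n}$ is defined by $v_w(y_i)\geq1/(nq_i)$ for $i\leq t$ and $v_w(y_i)\geq0$ for $i>t$, and it is a polydisc by \eqref{eq-coord}.

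On $\cH_\lambda$, the function $\chi(\gamma)=y_{ib}(\sigma\gamma-\gamma)$ satisfies the hypotheses of Lemma \ref{lem-key} with $\lambda_0=\lambda-b/n$ and $\lambda_1=2\lambda-b/n$. Applying the lemma to these functions one after the other, we pass from $\cH_\lambda$ to $\cH_{2\lambda}$. This proves the claim.

The kernel of $f=(\sigma-1)_{\sigma\in G_1}:B\to\prod_{G_1}B$ is a Weil restriction of $A$ from $L^{G_1}$. It is smooth, so $f$ is smooth onto its image. Choose a germ of a $K$-analytic map $\psi:\prod_{G_1}B\to B$, preserving the origin, whose restriction to $f(B)$ is a section of $f$. For $\lambda$ large, $\psi(f(\gamma))$ is $w$-bounded for all $w$ and all $\gamma\in\cH_\lambda(w)$. Then
$$\frac1{[G:G_1]}\sum_{\tau\in G/G_1}\tau\big(\gamma-\psi(f(\gamma))\big)$$
is a $w$-bounded map to $A$ over $K$. If $\gamma$ is a curve whose tangent vector lies in $\Lie\,A\subset\Lie\,B$, the new curve has the same tangent vector.

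Take such a $\lambda$ for which $\cH_\lambda$ is a polydisc, with coordinates $x_i$ and weights $u_i$. We have shown that $\xi\in\Lie\,A$ is tangent to a $(-r)$-bounded curve over $K$ if and only if it is tangent to a curve in $\cH_\lambda(-r)$. This means that $\min_i(v(dx_i(\xi))-u_i)\geq r$. The left hand side is a $\Q$-valued valuation on $\Lie\,A$, and it has an orthogonal basis because $K$ is complete and discretely valued. After rescaling and reordering this basis, we obtain (1).

We turn to (2). Choose a $(-j_a)$-bounded curve $\gamma_a$ with tangent vector $\xi_a$. The curve $\gamma_a(\pi^{-\lfloor dj_a\rfloor/d}T)$ over $K(d)$ is $0$-bounded. By \eqref{sss-bounded} and \eqref{sss-neron} it lies in $\cA(d)(R(d)[[T]])$, so its tangent vector lies in $\Lie\,\cA(d)$.

Conversely, $\Lie\,\cA(d)$ is spanned by eigenvectors of $\Gal(K(d)/K)$, which have the form $\pi^{b/d}\xi$ with $\xi\in\Lie\,A$. Since $\cA(d)$ is smooth, such a vector is tangent to a $0$-bounded curve $\gamma$ over $K(d)$. The average of the Galois conjugates of $\gamma(\pi^{-b/d}T)$ is a $(b/d)$-bounded curve over $K$ with tangent vector $\xi$. Hence $v_A(\xi)\geq-b/d$, and $\pi^{b/d}\xi$ lies in the span of the vectors in (2).
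\end{proof}

\sss\label{sss-dual} Let $\omega_1,\dots,\omega_g$ be the dual basis of $V$. We put
$$v_A\Big(\sum c_a\omega_a\Big)=\min_a\,(v(c_a)-j_a),\qquad \varpi=\omega_1\wedge\dots\wedge\omega_g.$$
The forms $\pi^{\lfloor dj_a\rfloor/d}\omega_a$ are a basis of $\Omega_{\can}(A(d))$. Consequently,
$$\Omega_{\can}(A)=\{\omega\in V\mid v_A(\omega)>-1\},\qquad\Omega_{\sat}(A)=\Big\{\sum c_a\omega_a\ \Big|\ c_a\in K^s,\ v(c_a)\geq j_a\Big\}.$$
We denote by $e(A)$ the least common denominator of the jumps.

\section{Logarithmic forms on models of an abelian variety}
\subsection{Twisting by the different}
\sss Let $F$ be the function field of $A$. By a \emph{divisor} $E$ we mean a discrete valuation $v_E$ on $F$, extending $v$, whose residue field has transcendence degree $g$ over $k$. We write $\cO_E$ for its valuation ring, $z$ for a uniformizer, and $N_E=1/v_E(z)$. Every component of the special fiber of a model of $A$ is a divisor, of multiplicity $N_E$. By Zariski's lemma \cite[8.3.26]{Liu}, every divisor is such a component on some model, and hence on all models that dominate it.

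The module $\Omega_E^{\log}$ of logarithmic differentials of $\cO_E$ over $R$ is finitely generated of rank $g$. Let $\delta_E$ be the length of its torsion submodule, and put
$$\cE_E=z^{-\delta_E}\cdot\mathrm{im}\big(\Omega^{\log}_E\to\Omega^1_{F/K}\big).$$
For a non-zero $\omega\in\Omega^1_{F/K}$ we put $v_E(\omega)=\max\{b\mid\omega\in z^b\cE_E\}/N_E$.

On a model $\cX$, let $\cE$ be the reflexive extension of $\Omega^1_{A/K}$ with stalk $\cE_E$ along each component $E$ of $\cX_k$. If $\cX$ is an $sncd$-model and $\omega^{\log}_{\cX/R}=\det\Omega^{\log}_{\cX/R}$, then a comparison in codimension one gives
$$\cE=\mathcal{H}om\Big(\bigwedge\nolimits^{g-1}\Omega^{\log}_{\cX/R},\ \omega^{\log}_{\cX/R}\Big).$$
So $\cE$ is a logarithmic version of the regular differential forms of Kunz and Barlet. For $g=1$, it is the logarithmic canonical sheaf.

\sss\label{sss-good} Let $\cO$ be a discrete valuation ring dominating $R$, or the strict henselization of a log regular model at a point of its special fiber. Let $\kappa$ be its residue field. The logarithmic differentials over $k$ of the induced log point $\Spec\kappa$ form an extension
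$$0\to\Omega^1_{\kappa/k}\to W(\cO)\to\kappa\otimes(\cO[1/\pi]^\times/\cO^\times)\to0.$$
Here $k$ carries the trivial log structure. We call $\cO$ \emph{good} if $\dlog\pi\neq0$ in $W(\cO)$. If $\cO\to\cO'$ is a local homomorphism and $\cO'$ is good, then $\cO$ is good. A discrete valuation ring is good if and only if its strict henselization is. It fails to be good exactly when $p>1$ and $\pi$ is the product of a $p$-th power and a unit with residue $1$.

\begin{lemma}\label{lem-free}
Let $x$ be a point of the special fiber of a log regular model $\cX$ of $A$. If the strict henselization $\cO$ at $x$ is good, then $\Omega^{\log}_{\cX/R}$ is free at $x$.
\end{lemma}
\begin{proof}
Let $\rho$ be the rank of $\cO[1/\pi]^\times/\cO^\times$. By log regularity, the maximal ideal of $\cO$ is generated by the non-units of the log structure and $\dim\cO-\rho$ further elements $t_i$. The quotient of $\Omega^{\log}_{\cX/R}\otimes\kappa$ by the $dt_i$ is $W(\cO)/\langle\dlog\pi\rangle$, which has dimension $\mathrm{trdeg}(\kappa/k)+\rho-1$. Since $\dim\cO+\mathrm{trdeg}(\kappa/k)=g+1$, the sheaf is generated by $g$ elements at $x$. As it has rank $g$, it is free there.
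\end{proof}

\subsection{An upper bound for the poles of invariant forms}
\begin{prop}\label{prop-trace}
For every divisor $E$ and every $\omega\in V$, we have $v_E(\omega)\geq v_A(\omega)$.
\end{prop}
\begin{proof}
We first prove the weaker statement
\begin{equation}\label{eq-rough}
\pi\,\Omega_{\can}(A)\subset\cE_E .
\end{equation}
Write $\cO=\cO_E$, and let $t_1,\dots,t_g\in\cO$ lift a separating transcendence basis of the residue field. The module $\Omega=\Omega^1_{\cO/R}$ is generated by $dz$ and the $dt_i$, subject to one relation $b\,dz+\sum b_i\,dt_i=0$. After adding $z$ to one of the $t_i$ if necessary, we may assume that $b$ divides all the $b_i$. Then the torsion submodule of $\Omega$ is isomorphic to $\cO/b$, and the $dt_i$ are a basis of the quotient.

Let $\cO_0$ be the completion of $R[t_1,\dots,t_g]_{(\pi)}$. The completion $\widehat\cO$ is finite over $\cO_0$, with separable extensions of fraction fields and residue fields. Its module of relative differentials is $\widehat\cO/b$, so its different is $(b)$ \cite[III, \S\S6--7]{Se}.

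Let $\omega=\sum a_i\,dt_i$ be an element of $\Omega_{\can}(A)$. We claim that $ba_i\in\cO$. By the definition of the different, it suffices to show that $\mathrm{Tr}(a_ih)\in\cO_0$ for every $h\in\cO$. Choose an affine open $U$ of a model that contains the generic point of $E$ and on which $h$ and the $t_l$ are regular. Denote by $\tau_l$ the element $t_l$ of $\cO_0$, put $\Lambda=\cO_0[[S]]$, and consider the closed subscheme of $U\times_R\Spec\Lambda$ defined by
$$t_i=\tau_i+Sh,\qquad t_l=\tau_l\quad(l\neq i).$$
Its closed fiber has an isolated point lying over the generic point of $E$. Since $\Lambda$ is henselian, the connected component $Z$ containing this point is finite over $\Lambda$. The fiber of $Z$ over $S=0$ is $\Spec\widehat\cO$. By the Jacobian criterion, $Z$ is \'etale over a neighbourhood of the point $S=0$ of the Dedekind scheme $\Spec\Lambda[1/\pi]$.

Summing the points in the fibers of $Z$ defines a morphism from this neighbourhood to $A$. It extends to $\Spec\Lambda[1/\pi]$ because $A$ is proper, and then to a morphism $\Sigma:\Spec\Lambda\to\cA$ by \eqref{sss-neron}. Hence the value of $\langle\Sigma^*\omega,\partial/\partial S\rangle$ at $S=0$ lies in $\cO_0$. Since $\omega$ is invariant, this value is the sum of the contributions of the geometric branches of $Z$, which is $\mathrm{Tr}(a_ih)$. This proves the claim.

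The module $\Omega$ embeds in $\Omega'=(\Omega\oplus\cO\,\dlog z)/(dz-z\,\dlog z)$, and $\Omega_E^{\log}$ is the quotient of $\Omega'$ by $\dlog\pi$. This element is killed by $\pi$. It follows that the length of $\cO/b$ is at most $\delta_E+N_E$. Together with the claim, this gives \eqref{eq-rough}.

Now let $d$ be prime to $p$, and let $E'$ be a divisor of $A(d)$ lying over $E$. The extensions $R\to R(d)$ and $\cO_E\to\cO_{E'}$ are tame, hence log \'etale. So $\Omega^{\log}_{E'}=\Omega^{\log}_E\otimes\cO_{E'}$ and $\cE_{E'}=\cE_E\otimes\cO_{E'}$. Applying \eqref{eq-rough} over $R(d)$ to the form $\pi^{\lfloor dj_a\rfloor/d}\omega_a$, we find that $v_E(\omega_a)\geq-j_a-1/d$. It remains to let $d$ tend to infinity.
\end{proof}

\sss\label{sss-nu} For a divisor $E$, define integers $\nu_1(E)\leq\dots\leq\nu_g(E)$ by requiring that there is a basis $(\eta_a)$ of $\cE_E$ for which $(z^{-\nu_a(E)}\eta_a)$ is a basis of $\Omega_{\can}(A)\otimes\cO_E$. By Proposition \ref{prop-trace}, the forms $z^{\lfloor N_Ej_a\rfloor}\omega_a$ span a sublattice of $\cE_E$. By the monotonicity of elementary divisors,
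\begin{equation}\label{eq-nu}
\nu_a(E)\leq\lfloor N_Ej_a\rfloor\qquad(1\leq a\leq g).
\end{equation}
We call $E$ \emph{extremal} if $\sum_a\nu_a(E)=N_E\,c_{\tame}(A)$. In that case $\nu_a(E)=N_Ej_a$ for all $a$, and the sublattice above is all of $\cE_E$. In particular, $v_E=v_A$ on $V$.

\subsection{Extremal divisors}
\sss Let $\gamma_a$ be a $(-j_a)$-bounded curve with tangent vector $\xi_a$, and let $w\in\Q^g$ satisfy $w_a\geq-j_a$ for all $a$. The formal map $\sum\gamma_a(T_a)$ is $w$-bounded and is a formal isomorphism at the origin. By \eqref{sss-bounded}, it embeds $F$ in the fraction field of $\Lambda_w$.

\begin{prop}\label{prop-gauss}
The restriction of $v_w$ to $F$ is a divisor $E_w$. Its valuation ring is good, and $\Omega^{\log}_{E_w}$ is free. If $h\in F$ is such that $h\varpi\in\bigwedge^g\Omega^{\log}_{E_w}$, then $v_w(h)\geq-\sum w_a$.
\end{prop}
\begin{proof}
Let $\cO$ be the discrete valuation ring of this restriction, $\kappa$ its residue field, and $\Omega^{\log}$ its module of logarithmic differentials over $R$. If $\cO$ were not good, then by taking initial forms we would get $\pi f_1^p=f_2^p$ for non-zero $f_1,f_2\in k[\pi^{\pm1}][[T]]$, with $p>1$. The exponents of $\pi$ show that this is impossible. Hence $\cO$ is good, and
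$$\dim_\kappa(\Omega^{\log}\otimes\kappa)=\dim_\kappa\Omega^1_{\kappa/k}\leq\mathrm{trdeg}(\kappa/k)\leq g.$$

The derivations $D_b=T_b\,\partial/\partial T_b$ satisfy $v_w(D_bf/f)\geq0$, so they take values with $v_w\geq0$ on $\Omega^{\log}$. On the other hand, $\Delta=\det\langle\omega_a,D_b\rangle$ is an element of $\Lambda_w[1/\pi]$ in which $T_1\cdots T_g$ has coefficient $1$. Thus $\Delta\neq0$ and $v_w(\Delta)\leq\sum w_a$. By Cramer's rule, the image of $\Omega^{\log}$ in $\Omega^1_{F/K}$ is bounded, and hence free of rank $g$. So the displayed inequalities are equalities. This shows that $E_w$ is a divisor and that $\Omega^{\log}$ is free. The last assertion follows from $v_w(h\Delta)\geq0$.
\end{proof}

\begin{prop}\label{prop-extremal}
There is an extremal divisor of multiplicity $e(A)$. Moreover, the special fiber of every log regular model $\cX$ of $A$ has an extremal component.
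\end{prop}
\begin{proof}
Take $w_a=-j_a$ and $E=E_w$. Applying Proposition \ref{prop-gauss} to a generator $h\varpi$ of $\bigwedge^g\cE_E$, we get $\sum\nu_a(E)\geq N_E\,c_{\tame}(A)$. So $E$ is extremal, by \eqref{eq-nu}. The multiplicity $N_E$ divides $e(A)$ by construction, and the numbers $N_Ej_a$ are integers. Hence $N_E=e(A)$.

Let $x$ be the center of $E$ on $\cX$. By \eqref{sss-good} and Lemma \ref{lem-free}, the sheaf $\Omega^{\log}_{\cX/R}$ is free at $x$. Let $h\varpi$ be a generator of its determinant. Then $h$ is a unit in $\cO_{\cX,x}[1/\pi]$, and $v_{E_i}(h)=\sum_a\nu_a(E_i)/N_i$ for each component $E_i$ through $x$. Let $c$ be the largest of these numbers. Since $\cX$ is normal, $\pi^{mc}/h^m$ is regular at $x$ for sufficiently divisible $m>0$. Therefore
$$c\geq v_w(h)\geq c_{\tame}(A),$$
where the second inequality comes from Proposition \ref{prop-gauss}. A component that realizes $c$ is thus extremal.
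\end{proof}

\subsection{A logarithmic interpretation of the jumps}
\sss\label{sss-large} Fix a model $\cX_0$ of $A$ that has an extremal component; it exists by Proposition \ref{prop-extremal}. We call a model \emph{sufficiently large} if it dominates $\cX_0$. Every model is dominated by a sufficiently large one. For a model $\cX$ and $r\in\R$, we put
$$V_r(\cX)=H^0\big(\cX,\cE(\lfloor r\cX_k\rfloor)\big)\subset V,$$
where twists by Weil divisors are taken in the reflexive sense.

\begin{theorem}\label{thm-log}
Let $A$ be an abelian $K$-variety, and let $\cX$ be a model of $A$ that is log regular or sufficiently large. Then $V_r(\cX)=\{\omega\in V\mid v_A(\omega)\geq-r\}$ for all $r$; in particular, this lattice does not depend on $\cX$. Moreover:
\begin{enumerate}
\item We have $\Omega_{\can}(A)=H^0(\cX,\cE(\cX_k-\cX_{k,\red}))$.
\item Let $K'\subset K^s$ be an extension of $K$ whose degree $m$ is divisible by all the multiplicities in $\cX_k$, with valuation ring $R'$ and uniformizer $\pi'$. Then
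$$\Omega_{\sat}(A)=\Big(\bigoplus_{b=0}^{m-1}(\pi')^b\,V_{b/m}(\cX)\Big)\otimes_{R'}R^s.$$
\item The jumps of $A$ are the valuations of the elementary divisors of the inclusion $\Omega_{\sat}(A)\subset\Omega_{\can}(A)\otimes R^s$. The multiplicity of $j\in[0,1)$ as a jump is $\dim_kV_j(\cX)/V_{j-\varepsilon}(\cX)$, for small $\varepsilon>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The components $E_i$ of $\cX_k$ satisfy $v_{E_i}\geq v_A$ on $V$ by Proposition \ref{prop-trace}, and equality holds for an extremal component. Hence $v_A=\min_iv_{E_i}$, which is the first assertion. The right hand side of (1) is defined by $\min_iv_{E_i}>-1$. The direct sum in (2) consists of the forms $\sum c_a\omega_a$ with $c_a\in K'$ and $v(c_a)\geq j_a$. The numbers $mj_a$ are integers, because $\cX_k$ has an extremal component. All statements now follow from \eqref{sss-dual}.
\end{proof}

\begin{remark}
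Suppose that $\cX$ is an $sncd$-model, and let $f:\mathscr D\to\cX$ be its base change to $R'$ in the category of fine and saturated log schemes. The monoid computation of \cite[\S5.3]{EHN} gives $f_*\cO_{\mathscr D}=\bigoplus_b(\pi')^b\cO_{\cX}(\lfloor(b/m)\cX_k\rfloor)$. So (2) reads $\Omega_{\sat}(A)=H^0(\mathscr D,f^*\cE)\otimes_{R'}R^s$, which is the form in which the result for curves is stated there. Likewise, the identity $v_A=\min_iv_{E_i}$ extends the description in \cite{KMW}.
\end{remark}

\section{Formulas for the jumps of an abelian variety}
\subsection{The general formula}
\begin{theorem}\label{thm-formula}
Let $A$ be an abelian $K$-variety, and let $\cX$ be a model of $A$ that is log regular or sufficiently large. Write $\cX_k=\sum N_iE_i$. Then
$$j_a=\max_i\frac{\nu_a(E_i)}{N_i}\qquad(1\leq a\leq g).$$
There is a component that realizes all these maxima, and its multiplicity is divisible by $e(A)$.
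\end{theorem}
\begin{proof}
The inequality $\geq$ is \eqref{eq-nu}. By Proposition \ref{prop-extremal} and \eqref{sss-large}, some $E_i$ is extremal, and for this component $\nu_a(E_i)=N_ij_a$ for all $a$.
\end{proof}

By Theorem \ref{thm-log}(1), the numbers $\nu_a(E_i)$ can be computed on $\cX$ without reference to the N\'eron model.

\subsection{Jumps and numerical data}
\sss Let $\cX$ be an $sncd$-model of $A$, with $\cX_k=\sum_{i\in I}N_iE_i$. Let $\mu_i$ be the order of the pole along $E_i$ of $\varpi$, viewed as a rational section of $\omega^{\log}_{\cX/R}$. We call $J\subset I$ \emph{primitive} if $\bigcap_{i\in J}E_i\neq\emptyset$ and $\gcd_{i\in J}N_i=1$. The \emph{numerical data} of $\cX$ are the pairs $(N_i,\mu_i)$ and the list of primitive sets.

\begin{theorem}\label{thm-num}
For every integer $d\geq1$, we have
$$\sum_{a=1}^g\lfloor dj_a\rfloor=\max\Big\{\sum_{i\in J}k_i\mu_i\ \Big|\ J\text{ primitive},\ (k_i)\in\N^J,\ \sum_{i\in J}k_iN_i=d\Big\}.$$
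\end{theorem}
For $d$ prime to $p$, identities of this kind are familiar from the computation of motivic zeta functions on weak N\'eron models; see \cite{HN}. The point is that $d$ may be divisible by $p$.
\begin{proof}
Let $J$ be primitive. Some $N_i$ with $i\in J$ is prime to $p$, so the strict henselizations of $\cX$ at the points of $\bigcap_{i\in J}E_i$ are good. By Lemma \ref{lem-free} and \eqref{eq-nu},
\begin{equation}\label{eq-mu}
\mu_i=\sum_a\nu_a(E_i)\leq\sum_a\lfloor N_ij_a\rfloor\qquad(i\in J).
\end{equation}
Since $\sum_ik_i\lfloor N_ij_a\rfloor\leq\lfloor dj_a\rfloor$, this gives the inequality $\geq$.

For the converse, take $w_a=-\lfloor dj_a\rfloor/d$, and let $x$ be the center of $E_w$ on $\cX$. Let $J_0$ index the components through $x$, let $z_i$ be a local equation for $E_i$, and put $k_i=d\,v_w(z_i)\in\N$ for $i\in J_0$. Then $\sum k_iN_i=d$. The sheaf $\Omega^{\log}_{\cX/R}$ is free at $x$, and $\prod z_i^{\mu_i}\varpi$ generates its determinant. Proposition \ref{prop-gauss} therefore yields $\sum k_i\mu_i\geq\sum_a\lfloor dj_a\rfloor$.

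It remains to find a primitive set containing $J_0$. Let $w'$ run through a sequence decreasing to $w$, with denominators prime to all the $N_i$. Passing to a subsequence, we may assume that the centers $x'$ of the $E_{w'}$ lie in a fixed affine open $U$ on which all the $E_i$ are principal. By \eqref{sss-gauss}, the valuations $v_{w'}$ converge pointwise to $v_w$ on $F$. Hence $x\in U$, and eventually $v_{w'}(z_i)>0$ for all $i\in J_0$. The set $J$ of components through $x'$ then contains $J_0$. The equality $\sum_{i\in J}N_iv_{w'}(z_i)=1$ shows that $\gcd_{i\in J}N_i$ divides the denominator of $w'$. So $J$ is primitive.
\end{proof}

Changing the volume form adds a multiple of $(N_i)$ to $(\mu_i)$. By the case $d=1$, our normalization is characterized by $\max\{\mu_i\mid N_i=1\}=0$.

\begin{cor}\label{cor-num}
Let $\cX$ be an $sncd$-model of $A$.
\begin{enumerate}
\item The maximum of $\mu_i/N_i$, over the indices $i$ that belong to a primitive set, is $c_{\tame}(A)$. If such an index attains it, then $j_a=\nu_a(E_i)/N_i$ for all $a$.
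\item The number of jumps with a given denominator, and the difference between the multiplicities of $j$ and $1-j$ for each $j\in(0,1)$, are determined by $g$ and the numerical data of $\cX$, independently of the characteristic of $k$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), combine \eqref{eq-mu} with Theorem \ref{thm-num} for $d=e(A)$.

For (2), let $m$ be the least common multiple of the $N_i$. The sum of fractional parts $\varphi(d)=\sum_a\{dj_a\}$ is $m$-periodic, and the numerical data determine it by (1) and Theorem \ref{thm-num}. The number $\varphi(d)+\varphi(-d)$ counts the jumps with $dj_a\notin\Z$, which gives the first assertion.

Next, we have $\varphi(d)-\varphi(-d)=2\sum_a(\!(dj_a)\!)$, where $(\!(\cdot)\!)$ is the sawtooth function. So it suffices to show that an odd function $\alpha$ on $m^{-1}\Z/\Z$ vanishes if $\sum_j\alpha(j)(\!(dj)\!)=0$ for all $d$. This is the fact behind the terminal lemma \cite[\S5]{Re}; we recall the argument. Put $\beta(n)=\sum_j\alpha(j)\sin(2\pi nj)$, where for once $\pi$ has its usual meaning. By the Fourier expansion of the sawtooth function, $\sum_{n\geq1}\beta(nd)/n=0$ for all $d$. If $\beta\neq0$, let $d_0$ be the largest value of $\gcd(n,m)$ with $\beta(n)\neq0$. Then $n\mapsto\beta(nd_0)$ is a non-zero combination $\sum a_\chi\chi$ of odd Dirichlet characters modulo $m/d_0$. Taking $d=td_0$ gives $\sum a_\chi L(1,\chi)\chi(t)=0$ for all $t$, which contradicts $L(1,\chi)\neq0$.
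\end{proof}

\section{The jumps of a Picard variety}
\subsection{A formula in terms of Witt vectors}
\sss Let $X$ be a smooth, proper and geometrically connected $K$-variety with a zero-cycle of degree one. Let $P=(\Pic^0_{X/K})_{\red}$ be its Picard variety, so that $\Lie\,P\subset H^1(X,\cO_X)$. The zero-cycle guarantees that there is a Poincar\'e bundle on $X\times P$. For $r\in\R$, put
$$\Lie^rP=\{\xi\in\Lie\,P\mid v_P(\xi)\geq r\}.$$
By Theorem \ref{thm-disc}, the multiplicity of $j\in[0,1)$ as a jump of $P$ is the length of $\Lie^rP/\Lie^{r'}P$, for any $r\leq j<r'$ close to $j$.

Let $\cX$ be an $sncd$-model of $X$, with $\cX_k=\sum N_iE_i$. We put $\cI_r=\cO_{\cX}(-\lceil r\cX_k\rceil)$, and we consider the sheaf of multiplicative groups
$$\W(r)=1+\prod_{n\geq1}\cI_{nr}\,T^n.$$
For $r=0$, this is the sheaf of big Witt vectors. In general it is the big version of Tanaka's Witt divisorial sheaf \cite{Ta} attached to $-r\cX_k$. Taking the coefficient of $T$ defines a homomorphism $\W(r)\to\cI_r$. The use of Witt vectors to detect the reduced Picard scheme over a field goes back to Serre and Mumford \cite[Lecture 27]{Mu}.

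\begin{theorem}\label{thm-pic}
For every $r\in\Z_{(p)}$, the lattice $\Lie^rP$ is the image of
$$H^1(\cX,\W(r))\to H^1(X,\cO_X).$$
Thus the jumps of $P$, with their multiplicities, are the places in $[0,1)$ where these images jump.
\end{theorem}
\begin{proof}
Let $d$ be the denominator of $r$. Suppose first that $\xi$ comes from a cocycle with values in $\W(r)$. Let $\cX(d)$ be the normalization of $\cX\times_RR(d)$, and put $S=\pi^rT$. Since $\pi^{-nr}\cI_{nr}\subset\cO_{\cX(d)}$, the cocycle defines a compatible system of line bundles on $\cX(d)$ over the rings $R(d)[S]/(S^n)$. By Grothendieck's existence theorem, this system comes from a line bundle over $R(d)[[S]]$. The resulting morphism $\Spec R(d)[[S]][1/\pi]\to\Pic_{X/K}$ has an integral source and sends $S=0$ to the origin, so it factors through $P$. By \eqref{sss-neron}, it extends to the N\'eron model of $P(d)$. Its tangent vector $\pi^{-r}\xi$ therefore lies in the Lie algebra of that model, and $v_P(\xi)\geq r$ by Theorem \ref{thm-disc}(2).

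Conversely, suppose that $v_P(\xi)\geq r$. By Theorem \ref{thm-disc}(1) and \eqref{sss-bounded}, there is a line bundle $\cL$ on $X\times\Spec\Lambda_{-r}[1/\pi]$ with a trivialization $s_0$ at $T=0$, whose first order deformation class is $\xi$. Cover $\cX$ by affine opens $U=\Spec Q$ on which each $E_i$ has an equation $z_i$. The ring $Q_r=\prod_{n\geq0}\cI_{nr}(U)T^n$ is an algebra over $Q$ and over $\Lambda_{-r}$. We show that $s_0$ extends to a generator of $\cL$ over $Q_r[1/\pi]$.

Let $Q'$ be obtained from $Q$ by formally adjoining a $d$-th root of each $z_i$. It is regular, and $Q$ is its ring of invariants under a finite group $H$ of order prime to $p$. Put $S'=T\prod z_i^{rN_i}$ and let $H$ fix $T$. Then $Q_r=Q'[[S']]^H$. As $Q'[[S']]$ is regular, the pullback of $\cL$ to $Q'[[S']][1/\pi]$ extends to a line bundle over $Q'[[S']]$. Any such line bundle is pulled back from its restriction to $S'=0$. Hence $s_0$ extends to a generator $s$ over $Q'[[S']][1/\pi]$.

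A unit $u$ of this last ring with constant term $1$ lies in $1+S'Q'[[S']]$. Indeed, for each height one prime of $Q'$ containing $\pi$, the associated Gauss valuation is non-positive on both $u$ and $u^{-1}$, so it vanishes on $u$. We apply this to the ratios $\sigma(s)/s$ for $\sigma\in H$. Their average is again a unit, so $|H|^{-1}\sum\sigma(s)$ is an invariant generator extending $s_0$. It descends to $Q_r[1/\pi]$.

By the same remark on units, the ratios of these generators on the overlaps of the cover are sections of $\W(r)$. They form a cocycle whose image is $\xi$.
\end{proof}

\subsection{A formula on the special fiber}
\sss For $j\in\R$, let $D_j$ be the reduced divisor formed by the $E_i$ with $jN_i\in\Z$. For small $\varepsilon>0$ we have $\cI_{j-\varepsilon}=\cI_j$, and an exact sequence
\begin{equation}\label{eq-seq}
0\to\cI_{j+\varepsilon}\to\cI_j\to\cI_j|_{D_j}\to0.
\end{equation}

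\begin{cor}\label{cor-pic}
Assume that $\Pic_{X/K}$ is smooth, and that $H^2(\cX,\cI_r)$ has no torsion for any $r$. Then the multiplicity of $j\in[0,1)$ as a jump of $P$ is equal to
$$\dim_kH^1\big(D_j,\cO_{\cX}(-\lceil j\cX_k\rceil)|_{D_j}\big).$$
\end{cor}
\begin{proof}
We first show that $H^0(D_j,\cI_j|_{D_j})$ is $k$ if $j\in\Z$, and zero otherwise. The first case holds because $\cX_{k,\red}$ is connected. In the second case, a suitable power of a section is a function on $\cX_{k,\red}$, hence a constant. It vanishes on the components outside $D_j$, and there are such components because the zero-cycle forces $\gcd N_i=1$. So the section is zero.

It follows that all the maps $H^1(\cI_{j+\varepsilon})\to H^1(\cI_j)$ are injective, and hence that the modules $H^1(\cI_r)$ have no torsion. By \eqref{eq-seq} and the hypothesis on $H^2$, the cokernel of this map is $H^1(D_j,\cI_j|_{D_j})$.

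By Theorem \ref{thm-pic}, it now suffices to show that $H^1(\W(r))\to H^1(\cI_r)$ is surjective. Fix an affine cover. The obstruction to lifting a cocycle modulo $T^n$ to a cocycle modulo $T^{n+1}$ lies in $H^2(\cX,\cI_{nr})$. It vanishes on the generic fiber, because $\Pic_{X/K}$ is smooth. So it is a torsion class, and therefore zero.
\end{proof}

\subsection{Examples}
\sss If $X$ is a curve, both hypotheses of Corollary \ref{cor-pic} hold. By Serre duality on $D_j$ and the computation of $H^0$ above, the multiplicity of $j$ is
$$\chi\big(D_j,\omega^{\log}_{\cX/R}(\lfloor j\cX_k\rfloor)|_{D_j}\big)+\delta_{j,0}.$$
Evaluating this Euler characteristic by Riemann--Roch gives \cite[Theorem 5.4.1]{EHN}.

\sss Let $A$ be an elliptic curve of type $II$, in any residue characteristic. Its minimal $sncd$-model has a central component with $(N,\mu)=(6,1)$, which meets three components with data $(1,0)$, $(2,0)$ and $(3,0)$. The only maximal primitive set consists of the components of multiplicities $1$ and $6$. Theorem \ref{thm-num} gives $\lfloor dj_1\rfloor=\lfloor d/6\rfloor$, so $j_1=1/6$.

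\sss Finally, we show that $\W(r)$ cannot be replaced by $\cI_r$ in Theorem \ref{thm-pic}, even when the Picard scheme is smooth. Let $R=k[[\pi]]$ with $p>2$, and put $\lambda=\pi^{1/2}$. By the Godeaux--Serre--Raynaud construction \cite[\S4.2]{Ra}, there is a complete intersection surface $Y$ over $k$ with a free action of $\alpha_p$ and smooth quotient $Z$. Then $H^1(Y,\cO_Y)=0$, and $H^1(Z,\cO_Z)=\mathrm{Hom}(\alpha_p,\mathbb G_a)$ is spanned by a non-zero class $\eta$. Let $\iota:\alpha_p\to C$ be an embedding in a supersingular elliptic curve. Define
$$\cX'=(Y\times C\times\Spec R(2))/\alpha_p,\qquad a\cdot(y,c)=(ay,\,c+\iota(\lambda a)).$$
This is a $C$-torsor over $Z\times\Spec R(2)$, with special fiber $Z\times C$. It carries the involution $(y,c,\lambda)\mapsto(y,-c,-\lambda)$. Blowing up the fixed locus and taking the quotient, we obtain an $sncd$-model $\cX$ of a threefold $X$ over $K$. Its special fiber has multiplicities $2,1,1,1,1$, so $X$ has a rational point.

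The generic fiber of $\cX'$ is a fibration over $C/\alpha_p$, locally trivial for the flat topology, with fiber $Y$. So $\Pic^0_{X/K}$ is the ramified quadratic twist of the dual of $C/\alpha_p$. It has type $I_0^*$, and its jump is $1/2$.

On the other hand, $H^1(\cX',\cO_{\cX'})$ is free of rank one over $R(2)$. It is generated by the invariant class $\eta$, since $\eta$ is non-zero on $Z\times C$. Its decomposition into eigenspaces is $H^1(\cX,\cI_0)\oplus\lambda^{-1}H^1(\cX,\cI_{1/2})$. Hence $H^1(\cX,\cI_{1/2})=\pi R\eta=H^1(\cX,\cI_1)$, and the lattices $H^1(\cX,\cI_r)$ do not jump at $1/2$.

\end{document}
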